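\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}

\newcommand{\nat}{\mathbb N}
\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mfm}{\mathfrak m}
\newcommand{\mfp}{\mathfrak p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ffps}[2]{#1(\!(#2)\!)}
\newcommand{\rfps}[2]{#1[\![#2]\!]}
\newcommand{\sos}[2]{\mathsf{\Sigma}_{#1}{#2}^2}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{qu}[equation]{Question}

\title[The largest level of an extension of a power series field]
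{The largest level of a finite extension of $\ffps{\rr}{X_0,\dots,X_n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The largest level of a nonreal finite extension of
$\ffps{\rr}{X_0,\dots,X_n}$ is determined for infinitely many $n$.
It equals $2n$ when $n\geq 2$ is a power of $2$.
The extremal fields come from isolated singularities whose exceptional divisor
consists of two conjugate varieties meeting along a quadric.
For the same $n$, the largest Pythagoras number of a nonreal function field in
$n$ variables over $\rr(\!(t_1)\!)\dots(\!(t_r)\!)$ is $2n+1$ whenever $r\geq 2$.

\medskip\noindent
{\sc Classification (MSC 2020):} 11E25, 12D15, 32S45
\end{abstract}

\maketitle

\section{Introduction}

In 1965, A.~Pfister \cite{Pf65} proved that the least number of squares adding up
to $-1$ in a field is a power of $2$ whenever it is finite.
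He realised the value $2^k$ in the function field of a real quadric of dimension
$2^k-1$.
Two years later he showed that $2^n$ squares suffice in transcendence degree $n$
over $\rr$ \cite{Pf67}.
Thus the examples grow linearly with the dimension, and the bound exponentially.
This article concerns the corresponding gap for fields of formal power series.

Let $F$ be a field of characteristic $0$, and let $\sos{k}{F}$ be the set of sums
of $k$ squares in $F$.
The \emph{level} $s(F)$ is the least $k$ with $-1\in\sos{k}{F}$.
The \emph{Pythagoras number} $p(F)$ is the least $k$ such that $\sos{k}{F}$ contains
all sums of squares. Either may be infinite.
The field is \emph{nonreal} if $s(F)$ is finite, and then
$s(F)\leq p(F)\leq s(F)+1$.

For $n\geq 1$ we set $K_n=\ffps{\rr}{X_0,\dots,X_n}$ and
\begin{eqnarray*}
s_n & = & \sup\{s(F)\mid F/K_n \mbox{ a finite nonreal extension}\},\\
p_n & = & \sup\{p(F)\mid F/K_n \mbox{ a finite nonreal extension}\}.
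\end{eqnarray*}
Y.~Hu \cite[Theorem 5.1]{Hu15} proved that $s_1\leq 2$, and O.~Benoist
\cite[Theorem 0.1]{Ben20} proved that $s_n\leq 2^n$ for all $n$.
K.J.~Becher and M.~Zaninelli \cite[Question 1.1]{BZ} ask whether the resulting bound
$p(F)\leq 2^n+1$ also holds for the real finite extensions of $K_n$.

Lower bounds for $s_n$ arise from cones over projective varieties without real
points, as in \cite{Ben20}.
Together with the theorem of Cassels, Ellison and Pfister \cite{CEP71}, they show that
$s_n=2^n$ for $n\leq 2$.
Whether this equality persists is left open in \cite{Ben20}.

\begin{qu}\label{Q}
What are the values of $s_n$ and $p_n$?
\end{qu}

We answer this question for infinitely many $n$.

\begin{thm}[Theorem \ref{T:exact}]\label{T:intro1}
For all $n\geq 2$ we have $n<s_n\leq 3n+1$.
If $k\geq 1$ is such that $2^k\leq n$ and $3n+1<2^{k+2}$, then
$$s_n=2^{k+1},$$
and if moreover $n\neq 2^k$, then $p_n=2^{k+1}+1$.
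\end{thm}

In particular $s_n=2n$ for $n=2,4,8,16,\dots$
For instance $s_8=16$, where the bound in \cite{Ben20} is $256$.

There is a parallel statement for function fields.
A function field in one variable over $\rr(\!(t_1)\!)\dots(\!(t_r)\!)$ has Pythagoras
number at most $3$, by \cite{BGVG14}; see \cite{BZ} for another proof.
In more variables we obtain the following.

\begin{thm}[Theorem \ref{T:fufi}]\label{T:intro2}
Let $n\geq 2$ be a power of $2$ and let $r\geq 2$.
Among the nonreal function fields in $n$ variables over
$\rr(\!(t_1)\!)\dots(\!(t_r)\!)$, the largest level is $2n$ and the largest Pythagoras
number is $2n+1$.
\end{thm}

These results fall short of a complete answer.
For the $n$ not covered by the second part of Theorem \ref{T:intro1}, two consecutive
powers of $2$ remain possible for $s_n$.
For real fields we obtain estimates and no exact values.
They answer the question of Becher and Zaninelli positively for $n\geq 4$
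(Corollary \ref{C:real}), but not for $n=2,3$.

The examples are constructed in Section \ref{S:sing}.
Their level is detected by a free involution on a topological space, an approach
that goes back to Dai, Lam and Peng \cite{DLP80}.
The obstruction is a power of the class $\omega$ of the associated double covering.
Benoist and Wittenberg \cite{BW} relate the powers of $\omega$ to sums of squares and
show that they satisfy unexpected relations on smooth varieties without real points.
We work instead with a reducible divisor, built from two conjugate varieties that meet
along a quadric.
The homology class of the quadric is divisible by $2$ in each of them, and this raises
the highest nonzero power of $\omega$ by one.
Since levels are powers of $2$, this one step doubles the level.

The upper bound is proved in Sections \ref{S:pos} and \ref{S:upper}.
It starts from the classical factorisation of a positive real polynomial according to
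the half-planes containing its roots.
For a family of such polynomials, we single out this factorisation by the sign of a
function, and we descend by Scharlau's norm principle.
Separating real components by signs of functions is a familiar device; see
\cite{Mah82}.

For quadratic forms we follow \cite{Lam05}.
Besides the basic properties of Pfister forms, we use two theorems found there.
By \emph{Scharlau's norm principle}, if $q$ is a form over $F$ and $L/F$ is a finite
extension, then $N_{L/F}$ maps similarity factors of $q_L$ to similarity factors
of~$q$.
By \emph{Cassels' theorem} \cite{Cas64}, a polynomial which is a sum of $k$ squares in
$F(T)$ is a sum of $k$ squares in $F[T]$.
We also use that
\begin{equation}\label{E:two}
\sos{2}{F}\cdot\sos{2k}{F}\subseteq\sos{2k}{F},
\end{equation}
which follows from the two-square identity.
All rings are commutative $\rr$-algebras, and all homomorphisms are $\rr$-linear.

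\section{Positive polynomials}\label{S:pos}

Let $\T$ be a compact Hausdorff space.
Let $B$ be a ring with a homomorphism to the ring of continuous functions $\T\to\rr$
whose image is dense for the uniform norm.
We write $b(x)$ for the value of $b\in B$ at $x\in\T$, and $P_x\in\rr[T]$ for the
polynomial obtained from $P\in B[T]$ by evaluating its coefficients at $x$.
We call $b$ \emph{positive} if $b(x)>0$ for all $x\in\T$.
We call $P$ \emph{positive} if its leading coefficient is positive and no $P_x$ has a
real root.
For a homomorphism $\phi:B\to F$, we denote the image of $P$ in $F[T]$ by $P^\phi$.

\begin{prop}\label{P:norm}
Let $P\in B[T]$ be positive, with leading coefficient $a$.
There exists a positive $c\in B$ with the following property.
For every homomorphism $\phi$ from $B$ to a field $F$ with $\phi(ac)\neq 0$, the form
$\la 1,1,\phi(c),\phi(c)\ra$ represents $P^\phi$ over $F(T)$.
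\end{prop}

\begin{proof}
After multiplying $P$ by $(1+T^2)^2$, we may assume that $\deg P=2m$ with $m\geq 1$.
The polynomial $\widetilde P=a^{2m-1}P(T/a)$ lies in $B[T]$, and it is monic and
positive.
Let $M$ be the $B$-algebra generated by an element $r$, the coefficients of a monic
polynomial $G$ of degree $m$ and those of a polynomial $H$ of degree less than $m$,
subject to the relations
$$r^2=a\quad\mbox{ and }\quad G^2+H^2=\widetilde P.$$
After tensoring with $\cc$, the second relation reads $(G+iH)(G-iH)=\widetilde P$.
It then defines the algebra of factorisations of $\widetilde P$ into two monic factors
of degree $m$, which is free of rank $\binom{2m}{m}$.
Hence $M$ is a projective $B$-module of rank $2\binom{2m}{m}$.

Let $h\in M$ be the sum of $r$ and the coefficient of $T^{m-1}$ in $H$, and let
$\chi\in B[Y]$ be the characteristic polynomial of $h$.
Consider $x\in\T$, and let $\theta_1,\dots,\theta_{2m}\in\cc$ be the roots of
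$\widetilde P_x$.
The roots of $\chi_x$, listed with multiplicities, are
$$\pm\sqrt{a(x)}+\frac{1}{2i}\Big(\sum_{j\notin I}\theta_j-\sum_{j\in I}\theta_j\Big)
\qquad\mbox{for } I\subseteq\{1,\dots,2m\} \mbox{ with } |I|=m.$$
This is clear when the $\theta_j$ are distinct, and it follows in general by continuity
in the coefficients of the polynomial.
Exactly $m$ of the $\theta_j$ have negative imaginary part.
Taking their indices for $I$, and taking the sign $+$, we obtain a real root $\mu(x)$
which is strictly larger than the real part of every other entry of the list.
Let $\mu'(x)$ be the largest of these other real parts.

The functions $\mu'<\mu$ are continuous on $\T$.
By compactness and density, there exists $\lambda\in B$ with
$\mu'(x)<\lambda(x)<\mu(x)$ for all $x\in\T$.
The monic polynomial $\chi_x$ has exactly one real root above $\lambda(x)$, and this
root is simple.
Therefore
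$$c=-\chi(\lambda)=-N_{M/B}(\lambda-h)$$
is positive.

Now let $\phi:B\to F$ be as in the statement, and consider the form
$q=\la 1,1,-P^\phi,-P^\phi\ra$ over $F(T)$.
Let $L$ be a residue field of the finite $F$-algebra $M\otimes_BF$.
Then $\phi(a)$ is a nonzero square in $L$ and $\widetilde P^\phi$ is a sum of two
squares in $L[T]$.
So $P^\phi$ is a sum of two squares in $L[T]$, and $q_{L(T)}$ is hyperbolic.
By Scharlau's norm principle, $N_{L/F}(L^\times)$ consists of similarity factors of $q$.
The nonzero element $-\phi(c)$ is a norm from $M\otimes_BF$, hence a product of norms
from such fields $L$.
It follows that $\la 1,\phi(c)\ra\otimes q$ is hyperbolic.
Thus $P^\phi$ is a similarity factor of $\la 1,1,\phi(c),\phi(c)\ra$, and in particular
it is represented by this form.
\end{proof}

In the rest of this section and in the next, $R$ is a henselian local ring with maximal
ideal $\mfm$ and residue field $\rr$. It need not be noetherian.
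For $n\geq 0$ we set
$$B_n=R[x_1,y_1,\dots,x_n,y_n]/(x_1^2+y_1^2-1,\dots,x_n^2+y_n^2-1).$$
Let $\T^n$ be the set of homomorphisms $B_n\to\rr$ that vanish on $\mfm$.
This is a product of $n$ circles.
By the Stone--Weierstrass Theorem, the preceding discussion applies to $B_n$ and $\T^n$.

\begin{prop}\label{P:torus}
Let $n\geq 1$ and let $\phi$ be a homomorphism from $B_n$ to a field $F$. Then:
\begin{enumerate}[$(a)$]
\item $\phi(f)\in\sos{2n}{F}$ for every positive $f\in B_n$.
\item If $\phi(f)=0$ for some positive $f\in B_n$, then $s(F)\leq 2n$.
\end{enumerate}
\end{prop}

\begin{proof}
If $f$ is positive, then so is $f-\varepsilon$ for small $\varepsilon>0$.
Hence $(a)$ implies $(b)$.
We prove $(a)$ by induction on $n$.

Changing the signs of $x_n$ and $y_n$ if necessary, we may assume that
$\phi(x_n)\neq 1$.
The substitution
$$x_n=\frac{T^2-1}{T^2+1},\qquad y_n=\frac{2T}{T^2+1}$$
turns $f$ into $P/(1+T^2)^{2e}$ for some $e\geq 1$ and some positive
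$P\in B_{n-1}[T]$ of degree~$4e$.
The leading coefficient $a$ of $P$ is the value of $f$ at $(x_n,y_n)=(1,0)$.
For $\tau=\phi(y_n)/(1-\phi(x_n))$ we have $1+\tau^2\neq 0$ and
$\phi(f)=P^\phi(\tau)/(1+\tau^2)^{2e}$.
By Cassels' theorem, it suffices to show that $P^\phi\in\sos{2n}{F(T)}$.

Suppose that $n=1$. Then $a$ is the square of a unit of $R$.
Modulo $\mfm$ we can write $a^{-1}P=G^2+H^2$, where $G+iH$ is the monic factor whose
roots are those in the lower half-plane.
Here $G$ and $H$ are coprime, $\deg G=2e$ and $\deg H<2e$.
So the map $(G',H')\mapsto GG'+HH'$ is a bijection from pairs of real polynomials of
degree less than $2e$ to real polynomials of degree less than $4e$.
As $R$ is henselian, the identity lifts to $R[T]$, and $P$ is a sum of two squares.

Suppose that $n\geq 2$, and choose $c\in B_{n-1}$ by Proposition \ref{P:norm}.
If $\phi(ac)=0$, then $s(F)\leq 2n-2$ by induction, and every element of $F(T)$ is a sum
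of $2n-1$ squares.
Otherwise $P^\phi=u+\phi(c)v$ with $u,v\in\sos{2}{F(T)}$.
By induction $\phi(c)\in\sos{2n-2}{F}$, and we conclude by \eqref{E:two}.
\end{proof}

\section{Bounding the level}\label{S:upper}

Let $n\geq 1$.
To make use of Proposition \ref{P:torus}, we need a finite morphism to a product of
projective lines.

\begin{lem}\label{L:pencils}
Let $Y\subseteq\pp^N_\rr$ be a closed subscheme of dimension at most $n$.
There exist real forms $a_1,b_1,\dots,a_n,b_n$ of degree $n+1$ such that, for every
$(\alpha_j:\beta_j)_{j}\in\pp^1(\cc)^n$, the equations
$\beta_ja_j=\alpha_jb_j$ for $1\leq j\leq n$ have only finitely many common solutions in
$Y(\cc)$.
\end{lem}

\begin{proof}
Let $0\leq k<n$.
Suppose that $k$ pairs of forms have been chosen such that, for every
$\xi\in\pp^1(\cc)^k$, the solution set $Y_\xi$ of the first $k$ equations has dimension
at most $n-k$.
Consider the pairs $(\xi,g)$ where $g$ is a complex form of degree $n+1$ vanishing on an
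$(n-k)$-dimensional component of $Y_\xi$.
They form a Zariski closed set, by the semicontinuity of fibre dimensions.
Any $n+2$ distinct points impose independent conditions on forms of degree $n+1$.
Hence, for fixed $\xi$, these forms $g$ have codimension at least $n+2$.
As $\xi$ varies, they sweep out a closed cone of codimension at least $n+2-k\geq 2$.
A general plane of forms contains no nonzero element of this cone, and real planes are
Zariski dense.
We take for $a_{k+1},b_{k+1}$ a basis of such a real plane.
\end{proof}

Let $\mc O$ be a finite $B_n$-algebra.
We denote by $Z(\mc O)$ the set of homomorphisms $\mc O\to\cc$ whose restriction to
$B_n$ belongs to $\T^n$, and we view elements of $\mc O$ as functions on this set.
It is a compact semialgebraic set with finite fibres over $\T^n$, so its dimension is at
most $n$.
Complex conjugation acts on it.

\begin{lem}\label{L:approx}
Assume that conjugation has no fixed point on $Z(\mc O)$.
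Then there is a sum of $n+1$ squares in $\mc O$ whose real part is negative on
$Z(\mc O)$.
\end{lem}

\begin{proof}
Set $Z=Z(\mc O)$.
Its quotient by conjugation is a compact polyhedron of dimension at most $n$, so the
double covering is induced by a map to $\pp^n(\rr)$.
Thus there are continuous functions $\gamma_0,\dots,\gamma_n:Z\to\rr$ with
$\sum_j\gamma_j^2=1$ and $\gamma_j(\bar\xi)=-\gamma_j(\xi)$ for $\xi\in Z$.
It suffices to approximate each function $g=i\gamma_j$ uniformly by elements of $\mc O$.

Let $\varepsilon>0$.
Since $g(\bar\xi)=\overline{g(\xi)}$, the Chinese Remainder Theorem provides for every
$x\in\T^n$ an element of $\mc O$ that agrees with $g$ on the fibre of $Z$ over $x$.
By compactness, it differs from $g$ by less than $\varepsilon$ over a neighbourhood of
$x$.
We cover $\T^n$ by finitely many such neighbourhoods, with corresponding elements
$g_l\in\mc O$, and take a subordinate partition of unity $(\psi_l)$.
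Then $|g-\sum_l\psi_lg_l|<\varepsilon$ on $Z$.
This inequality is preserved when the $\psi_l$ are replaced by sufficiently close
elements of $B_n$.
\end{proof}

\begin{prop}\label{P:finite}
Assume that conjugation has no fixed point on $Z(\mc O)$.
Then $s(F)\leq 3n+1$ for every field $F$ that admits a homomorphism $\phi:\mc O\to F$.
\end{prop}

\begin{proof}
By Proposition \ref{P:torus} $(b)$, we may assume that $\phi$ does not vanish on any
positive element of $B_n$.
Choose $z\in\mc O$ as in Lemma \ref{L:approx}, and set
$\zeta=\phi(z)\in\sos{n+1}{F}$.

Let $J=\{\Pi\in B_n[W]\mid \Pi(z)=0\}$.
For every $(x,w)\in\T^n\times[0,\infty)$ there exists $\Pi\in J$ with $\Pi_x(w)\neq 0$.
Indeed, otherwise $(x,w)$ would define a homomorphism $B_n[z]\to\rr$.
As $\mc O$ is integral over $B_n[z]$, it would extend to a point of $Z(\mc O)$ where $z$
has the value $w\geq 0$.

Fix a monic $\Pi_0\in J$.
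Its zero set in $\T^n\times[0,\infty)$ is compact.
So we find $\Pi_1,\dots,\Pi_l\in J$ such that $\Pi_0,\dots,\Pi_l$ have no common zero in
$\T^n\times[0,\infty)$.
Next, $\zeta$ is algebraic over the fraction field of $\phi(B_n)$.
Clearing denominators in its minimal polynomial, we obtain $\Lambda\in B_n[W]$ such that
$\zeta$ is a simple root of $\Lambda^\phi$.
For large $e\in\nat$ and then small $\varepsilon>0$, the polynomial
$$\Pi=\Pi_0^{2e}+\Pi_1^2+\dots+\Pi_l^2+\varepsilon\Lambda$$
is monic and takes only positive values on $\T^n\times[0,\infty)$.
Moreover $\zeta$ is a simple root of $\Pi^\phi$.
Since $\Pi(0)\in B_n$ is positive, we have $\zeta\neq 0$.

The polynomial $P=\Pi(T^2)$ is positive, and $\sqrt\zeta$ is a simple root of $P^\phi$.
By Propositions \ref{P:norm} and \ref{P:torus}, there is a nonzero $d\in\sos{2n}{F}$
such that the Pfister form $\beta=\la 1,1,d,d\ra$ represents $P^\phi$ over $F(T)$.
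Over $F(\sqrt\zeta)(T)$, it thus represents an element of odd order at $T=\sqrt\zeta$.
Hence $\beta$ is isotropic over $F(\sqrt\zeta)$.
So either $\beta$ is hyperbolic, or it is anisotropic and contains $\la 1,-\zeta\ra$.
In both cases $\la 1,d,d\ra$ represents $-\zeta$.
By \eqref{E:two} we get $-\zeta\in\sos{2n+1}{F}$.
As $0\neq\zeta\in\sos{n+1}{F}$, some nontrivial sum of $3n+2$ squares vanishes in $F$.
\end{proof}

\begin{thm}\label{T:upper}
Let $X\subseteq\pp^N_R$ be a closed subscheme whose special fibre has dimension at most
$n$ and has no real point.
Then $s(F)\leq 3n+1$ for every field $F$ over $R$ with $X(F)\neq\emptyset$.
\end{thm}

\begin{proof}
We apply Lemma \ref{L:pencils} to the special fibre.
Let $\Gamma\subseteq X\times_R(\pp^1_R)^n$ be defined by the equations
$\beta_ja_j=\alpha_jb_j$.
The projection $\Gamma\to(\pp^1_R)^n$ is quasi-finite at all points over $\mfm$.
The points where it is not quasi-finite form a closed set.
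As $\Gamma$ is proper over the local ring $R$, this set is empty.
So the projection is finite.

The complement of $\alpha^2+\beta^2=0$ in $\pp^1_\rr$ is isomorphic to the circle
$x^2+y^2=1$.
Hence $\mathrm{Spec}(B_n)$ is an open subscheme of $(\pp^1_R)^n$, and its preimage in
$\Gamma$ is the spectrum of a finite $B_n$-algebra $\mc O$.
A fixed point of conjugation on $Z(\mc O)$ would give a real point of the special fibre
of $X$, so there is none.

Any point of $X(F)$ lifts to $\Gamma(F)$, because the defining equations are linear in
$(\alpha_j,\beta_j)$.
If $\alpha_j^2+\beta_j^2$ vanishes at the lift for some $j$, then $s(F)=1$.
Otherwise the lift is a homomorphism $\mc O\to F$, and Proposition \ref{P:finite}
applies.
\end{proof}

\begin{cor}\label{C:upper}
Let $F$ be a nonreal field which is a finite extension of $K_n$, or which has
transcendence degree at most $n$ over $\rr(\!(t_1)\!)\dots(\!(t_r)\!)$ for some
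$r\geq 1$.
Then $s(F)\leq 3n+1$.
\end{cor}

\begin{proof}
Let $R$ be $\rfps{\rr}{X_0,\dots,X_n}$ in the first case, and the natural valuation ring
of rank $r$ of $\rr(\!(t_1)\!)\dots(\!(t_r)\!)$ in the second.
Choose $f_0,\dots,f_N\in F$, not all zero, with $\sum_jf_j^2=0$.
Let $X\subseteq\pp^N_R$ be the reduced closure of the image of the point
$(f_0:\dots:f_N)$.
Its special fibre lies on the quadric defined by the sum of the squares of the
coordinates, so it has no real point.

Let $\xi$ be a point of the special fibre, and let $\delta$ be the transcendence degree
of its residue field over $\rr$. It remains to see that $\delta\leq n$.
In the first case, the dimension inequality gives $\dim\mc O_{X,\xi}+\delta\leq n+1$,
and $\dim\mc O_{X,\xi}\geq 1$.
In the second case, any $n+1$ elements of $\mc O_{X,\xi}$ satisfy a polynomial equation
over $R$ in which some coefficient is a unit.
So their residues are algebraically dependent over $\rr$.
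\end{proof}

\section{Singularities of large level}\label{S:sing}

In this section $n=2^k$ with $k\geq 1$.
Homology and cohomology have coefficients in $\zz/2\zz$.
For a space $Y$ with a free involution $\sigma$, we denote by $\omega\in H^1(Y/\sigma)$
the class of the double covering.
It is compatible with equivariant maps, and it appears in the exact transfer sequence
\begin{equation}\label{E:transfer}
H^j(Y)\xrightarrow{\ \mathrm{tr}\ }H^j(Y/\sigma)\xrightarrow{\ \omega\ }
H^{j+1}(Y/\sigma).
\end{equation}
Let $Q\subseteq\pp^n(\cc)$ be the quadric $x_0^2+\dots+x_n^2=0$, with complex
conjugation as its involution $\sigma$.

\begin{lem}\label{L:grass}
The quotient $Q/\sigma$ is a closed connected manifold of dimension $2n-2$, and
$\la\omega^{2n-2},[Q/\sigma]\ra=1$.
\end{lem}

\begin{proof}
We assign to a point of $Q$ the oriented plane spanned by its real and imaginary parts.
This identifies $Q/\sigma$ with the Grassmannian of planes in $\rr^{n+1}$, and $\omega$
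with the first Stiefel--Whitney class of the tautological bundle.
By Pieri's formula, the number in question is the Catalan number
$\frac1n\binom{2n-2}{n-1}$ modulo $2$.
It is odd because $n$ is a power of $2$. See also \cite{St82}.
\end{proof}

The following proposition contains the obstruction.

\begin{prop}\label{P:obstruction}
Let $Y$ be a connected complex manifold with a free antiholomorphic involution $\sigma$.
Assume that $Q$ is embedded equivariantly in $Y$ and that $[Q]=0$ in $H_{2n-2}(Y)$.
Let $f_0,\dots,f_n$ be holomorphic functions on $Y$ with
$f_j\circ\sigma=\overline{f_j}$ for all $j$ and $f_0^2+\dots+f_n^2=0$.
Then $f_0=\dots=f_n=0$.
\end{prop}

\begin{proof}
Suppose not.
Let $\Gamma\subseteq Y\times Q$ be the closure of the graph of $(f_0:\dots:f_n)$.
This is an irreducible analytic set, stable under $\sigma$.
The projection $\Gamma\to Y$ is proper, and it is an isomorphism over a dense open set.
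The quotient $\Gamma/\sigma$ is locally homeomorphic to $\Gamma$, so it has a
fundamental class in Borel--Moore homology \cite{BH61}.
The direct image of this class is $[Y/\sigma]$.

We have $\omega^{2n-1}=0$ on $Q/\sigma$ for reasons of dimension, and hence also on
$\Gamma/\sigma$.
The projection formula gives $\omega^{2n-1}\cap[Y/\sigma]=0$.
By Poincar\'e duality, $\omega^{2n-1}=0$ on the manifold $Y/\sigma$.
So by \eqref{E:transfer} there exists $\theta\in H^{2n-2}(Y)$ with
$\mathrm{tr}(\theta)=\omega^{2n-2}$.
Then
$$\la\omega^{2n-2},[Q/\sigma]\ra=\la\theta,[Q]\ra=0,$$
which contradicts Lemma \ref{L:grass}.
\end{proof}

We want to apply this to the resolution of a singularity of dimension $n+1$.
The class of $Q$ is divisible by $2$ in $\pp^n(\cc)$, but there its normal bundle is
positive, and we need it to be negative.
Let $\mc L$ be the total space of $\mc O_Q(-2)$.

\begin{lem}\label{L:C}
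There exists a smooth connected complex projective variety $C$ of dimension $n$,
containing $Q$ as a divisor, such that:
\begin{enumerate}[$(a)$]
\item A neighbourhood of $Q$ in $C$ is isomorphic to a neighbourhood of the zero section
in $\mc L$, by a map which is the identity on $Q$.
\item $[Q]=0$ in $H_{2n-2}(C)$.
\item There is a line bundle $\mc H$ on $C$, trivial near $Q$, such that $\mc H(-2Q)$ is
ample.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x=(x_0,\dots,x_n)$ be the affine coordinates on $\pp^1(\cc)^{n+1}$.
The involution $\iota:x\mapsto -x$ has finitely many fixed points.
Consider the space of sections of $\mc O(4,\dots,4)$ spanned by $\sum_jx_j^2$ and by the
monomials of even total degree at least $4$.
It contains $\prod_{j\in I}x_j^4$ for every nonempty $I\subseteq\{0,\dots,n\}$, so the
origin is its only base point.
Let $W$ be the zero set of a general member.
Then $W$ is connected and stable under $\iota$.
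It is smooth outside the origin, by Bertini's Theorem, and it contains no other fixed
point of $\iota$.

The equation of $W$ can be written as $x^{\mathsf t}S(x)x=0$, where $S$ is a symmetric
matrix of even polynomials and $S(0)$ is the identity.
Near the origin we use the holomorphic coordinates $S(x)^{1/2}x$.
In these coordinates $W$ is the affine cone over $Q$, and $\iota$ is still
multiplication by $-1$.
Hence the blow-up $\widetilde W$ of $W$ at the origin is smooth.
Near its exceptional divisor it is isomorphic to $\mc O_Q(-1)$, with $\iota$ acting by
$-1$ on the fibres.
Outside this divisor, $\iota$ acts freely.

Set $C=\widetilde W/\iota$.
This variety is smooth and projective, and it satisfies $(a)$.
The double covering $\widetilde W\to C$ is branched exactly along $Q$.
So $\mc O_C(Q)$ is the square of a line bundle, which gives $(b)$.
Finally, $C\to W/\iota$ contracts $Q$ to a point and is an isomorphism elsewhere, and
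$\mc O_C(-Q)$ is ample on $Q$.
Therefore $(c)$ holds for the pull-back $\mc H$ of a sufficiently ample line bundle on
$W/\iota$.
\end{proof}

We now join $C$ to its conjugate by plumbing.

\begin{lem}\label{L:plumbing}
There exists a complex manifold $\mc X$ of dimension $n+1$, containing $C$ and equipped
with a free antiholomorphic involution $\sigma$, such that:
\begin{enumerate}[$(a)$]
\item $C$ and $\sigma(C)$ meet transversally along $Q$, and $\sigma$ induces complex
conjugation on $Q$.
\item For $E=C\cup\sigma(C)$, the line bundle $\mc O_{\mc X}(-E)|_E$ is ample.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\mc O_Q(-2)$ is defined over $\rr$, conjugation acts on $\mc L$.
We choose an invariant hermitian norm on $\mc L$, scaled in such a way that
$\{u\in\mc L\mid |u|<3\}$ is identified with a neighbourhood of $Q$ in $C$ on which
$\mc H$ is trivial.

Let $\mc N$ be the total space of $\mc H^{-1}(Q)$.
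On this neighbourhood, the line bundle $\mc H^{-1}(Q)$ is the pull-back of
$\mc O_Q(-2)$.
So the part of $\mc N$ above it is $\{(u,v)\in\mc L\oplus\mc L\mid |u|<3\}$.
Choose a hermitian norm on $\mc N$ which equals $|v|$ where $|u|\leq 2$, and let $U$ be
its open unit disc bundle.
Then $U$ contains $C$ as the zero section, and it contains the open set
$$D=\{(u,v)\in\mc L\oplus\mc L\mid |u|<1,\ |v|<1\}.$$
The map $\sigma_0(u,v)=(\bar v,\bar u)$ is an antiholomorphic involution of $D$.
It is free, as it covers conjugation on $Q$.

Let $U'$ be a copy of $U$ with the conjugate complex structure.
We obtain $\mc X$ by gluing $U$ and $U'$, identifying $d\in D$ with the copy of
$\sigma_0(d)$ in $U'$.
This identification is biholomorphic.
The result is Hausdorff: a sequence in $D$ that converges to a point of $U\setminus D$
has $|u|\to 1$, so its image under $\sigma_0$ has $|v|\to 1$ and has no limit in $U$.
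Exchanging the two copies defines a free antiholomorphic involution $\sigma$ of $\mc X$
which extends $\sigma_0$.

In $D$, the divisors $C$ and $\sigma(C)$ are given by $v=0$ and $u=0$, and they do not
meet elsewhere. This proves $(a)$.
It also shows that
$$\mc O_{\mc X}(E)|_C=\mc H^{-1}(Q)\otimes\mc O_C(Q)=\mc H^{-1}(2Q).$$
Hence $\mc O_{\mc X}(-E)$ is ample on $C$, and by symmetry also on $\sigma(C)$.
This proves $(b)$.
\end{proof}

\begin{thm}\label{T:example}
Let $n\geq 2$ be a power of $2$.
There exists a complete normal local domain $A$ with residue field $\rr$ and with an
isolated singularity, which is a finite extension of $\rfps{\rr}{X_0,\dots,X_n}$ and
whose fraction field has level $2n$.
\end{thm}

\begin{proof}
We take $\mc X$ and $E$ from Lemma \ref{L:plumbing}.
By Grauert's criterion \cite[\S 3]{Gr62}, a compact connected divisor with ample
conormal bundle in a complex manifold can be contracted to a normal point.
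Let $(V,o)$ be the singularity obtained by contracting $E$.
It is isolated and of dimension $n+1$, and $\mc O_{V,o}$ is the ring of germs of
holomorphic functions along $E$.
Let $A_0$ be the subring of those germs $f$ that satisfy $f\circ\sigma=\overline f$.
Then $\mc O_{V,o}=A_0\otimes_\rr\cc$.

We choose generators of the maximal ideal of $\mc O_{V,o}$ in $A_0$.
They embed $(V,o)$ in some $(\cc^N,0)$ in such a way that $\sigma$ becomes complex
conjugation.
Thus $A_0=\rr\{z_1,\dots,z_N\}/\mfp$ for a prime ideal $\mfp$ of the ring of convergent
power series.
As $\sigma$ is free on $\mc X$, the germ of real zeros of $\mfp$ is the origin.
By Risler's Nullstellensatz \cite{Ri76}, a prime ideal with real residue field is the
full ideal of its germ of real zeros.
Since $\mfp$ is not maximal, the fraction field of $A_0$ is nonreal.

Let $A$ be the completion of $A_0$ and let $F$ be its fraction field.
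As $A_0$ is excellent, $A$ is again a normal domain of dimension $n+1$ with an isolated
singularity.
A system of parameters makes it a finite extension of $\rfps{\rr}{X_0,\dots,X_n}$.
The field $F$ is nonreal.

Suppose that $s(F)\leq n$.
Then $f_0^2+\dots+f_n^2=0$ has a nonzero solution in $A$.
By Artin's theorem \cite{Ar68}, formal solutions of analytic equations can be
approximated to any order by convergent ones.
So there is a nonzero solution in $A_0$.
It is defined on a connected open neighbourhood $Y$ of $E$ which is stable under
$\sigma$.
Since $C\subseteq Y$, we have $[Q]=0$ in $H_{2n-2}(Y)$.
This contradicts Proposition \ref{P:obstruction}.

In view of Corollary \ref{C:upper}, we now have $n<s(F)\leq 3n+1<4n$.
Since $s(F)$ is a power of $2$, it equals $2n$.
\end{proof}

\section{Power series fields and function fields}

We recall how a valuation contributes to the Pythagoras number; compare
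\cite[\S 4]{BGVG14}.

\begin{lem}\label{L:val}
Let $F$ carry a discrete valuation whose residue field has characteristic $0$ and finite
level $s$.
Then $p(F)\geq s+1$.
\end{lem}

\begin{proof}
The form $s\times\la 1\ra$ is anisotropic over the residue field, so every nonzero
element of $\sos{s}{F}$ has even valuation.
On the other hand, there is $b\in\sos{s}{F}$ with residue $-1$.
If $\pi$ is a uniformiser, then one of $1+b$ and $(1+\pi)^2+b$ has valuation $1$.
\end{proof}

\begin{thm}\label{T:exact}
Let $n\geq 2$, and let $k$ be such that $2^k\leq n<2^{k+1}$. Then:
\begin{enumerate}[$(a)$]
\item $2^{k+1}\leq s_n\leq 3n+1$.
\item If $3n+1<2^{k+2}$, then $s_n=2^{k+1}$.
\item If $3n+1<2^{k+2}$ and $n\neq 2^k$, then $p_n=2^{k+1}+1$.
\end{enumerate}
\end{thm}

\begin{proof}
Set $m=2^k$.
Let $A$ be the finite extension of $\rfps{\rr}{X_0,\dots,X_m}$ given by Theorem
\ref{T:example}, and let $F_0$ be its fraction field.
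The fraction field $F$ of $\rfps{A}{X_{m+1},\dots,X_n}$ is a finite extension of $K_n$,
and
$$F_0\subseteq F\subseteq F_0(\!(X_{m+1})\!)\dots(\!(X_n)\!).$$
The outer two fields have level $2^{k+1}$, hence so does $F$.
Together with Corollary \ref{C:upper} this gives $(a)$.
Part $(b)$ follows because $s_n$ is a power of $2$.
If $n>m$, then the residue field of the $X_n$-adic valuation on $F$ has level $2^{k+1}$.
So $p(F)\geq 2^{k+1}+1$ by Lemma \ref{L:val}.
As $p_n\leq s_n+1$, we obtain $(c)$.
\end{proof}

\begin{thm}\label{T:fufi}
Let $k,n,r\geq 1$ be such that $2^k\leq n$ and $3n+1<2^{k+2}$.
Among the nonreal function fields in $n$ variables over
$\rr(\!(t_1)\!)\dots(\!(t_r)\!)$, the largest level is $2^{k+1}$.
If $r\geq 2$, then the largest Pythagoras number is $2^{k+1}+1$.
\end{thm}

\begin{proof}
The upper bounds follow from Corollary \ref{C:upper}.
Let $m$ and $A$ be as in the previous proof.
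Isolated singularities are algebraisable \cite[Theorem 3.8]{Ar69}.
So $A$ is the completion of the henselisation $A_1$ of the local ring of an
$(m+1)$-dimensional $\rr$-variety at a real point.
By algebraic approximation \cite[Theorem 1.10]{Ar69}, some nontrivial sum of squares
$f_0^2+\dots+f_N^2$ vanishes in $A_1$.

Choose a nonzero element $t_1$ of the maximal ideal of $A_1$.
It defines an embedding of $\rfps{\rr}{t_1}$ into $A$.
The fraction field of $A_1$ has transcendence degree $m$ over $\rr(t_1)$.
Hence the subfield $\ffps{\rr}{t_1}(f_0,\dots,f_N)$ of the fraction field of $A$ has
transcendence degree at most $m$ over $\ffps{\rr}{t_1}$.
It is nonreal, and its level is at least $2^{k+1}$.
Adjoining indeterminates does not change the level.
We thus obtain a function field $F_1$ in $n$ variables over $\ffps{\rr}{t_1}$ with
$s(F_1)=2^{k+1}$.

For $r\geq 2$, let $F$ be the compositum of $F_1$ and
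$\rr(\!(t_1)\!)\dots(\!(t_r)\!)$ inside $F_1(\!(t_2)\!)\dots(\!(t_r)\!)$.
This is a function field in $n$ variables of level $2^{k+1}$.
Lemma \ref{L:val}, applied to the $t_r$-adic valuation, shows that
$p(F)=2^{k+1}+1$.
\end{proof}

We finally record what follows for real fields.

\begin{cor}\label{C:real}
Let $n\geq 2$ and let $F/K_n$ be a finite extension. Then:
\begin{enumerate}[$(a)$]
\item $p(F)\leq 2s_n-1$. In particular $p(F)\leq 2^n+1$ if $n\geq 4$.
\item If $2^k<n$ and $3n+1<2^{k+2}$, then $2^{k+1}<p(K_n)<2^{k+2}$.
\end{enumerate}
\end{cor}

\begin{proof}
$(a)$ If $F$ is nonreal, then $p(F)\leq s_n+1\leq 2s_n-1$.
Let $F$ be real and let $a\in F^\times$ be a sum of squares.
Then $F(\sqrt{-a})$ is nonreal, so the anisotropic Pfister form $2s_n\times\la 1\ra$
becomes hyperbolic over it.
This form therefore contains $\la 1,a\ra$, whence $a\in\sos{2s_n-1}{F}$.
We have $2s_4-1=15$, and $2s_n-1\leq 6n+1\leq 2^n+1$ for $n\geq 5$.

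$(b)$ The upper bound follows from $(a)$ and Theorem \ref{T:exact}.
Let $m$, $A$ and $F_0$ be as in the proof of that theorem.
Choose $\vartheta$ in the maximal ideal of $A$ with $F_0=K_m(\vartheta)$.
Substituting $\vartheta$ for $X_{m+1}$ defines a homomorphism
$$\rfps{\rr}{X_0,\dots,X_n}\longrightarrow\rfps{A}{X_{m+2},\dots,X_n}.$$
Its image is a domain of dimension $n$, so its kernel is a prime ideal of height $1$.
The residue field of the corresponding discrete valuation on $K_n$ lies between $F_0$
and $F_0(\!(X_{m+2})\!)\dots(\!(X_n)\!)$, so it has level $2^{k+1}$.
Now Lemma \ref{L:val} applies.
\end{proof}

\begin{qu}
Is $s_n=2^{k+1}$ for all $n$ with $2^k\leq n<2^{k+1}$?
\end{qu}

\end{document}
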